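# Quasiconvexity and existence of minimizers for elastic energies that blow up under compression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Problem 1 of Ball's list of open problems in elasticity asks for the existence of minimizers for quasiconvex stored energies with $W(F)\to\infty$ as $\det F\to0^+$. We prove existence in two and three dimensions for $W^{1,p}$-quasiconvex energies, under Ball's stress growth conditions and suitable coercivity. We also obtain a relaxation formula without polyconvexity. The main step changes the boundary values of a nearly affine deformation while keeping its Jacobian positive and its energy under control.

## 1. Introduction

Let $n=2$ and $2\le p<\infty$, or $n=3$ and $3<p<\infty$. For a bounded open set $\Omega\subset\mathbb R^n$ put
$$\mathcal E(u)=\int_\Omega W(\nabla u)\,dx,\qquad u\in W^{1,p}(\Omega;\mathbb R^n).$$
We always assume:

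* **(H1)** $W:\mathbb R^{n\times n}\to[0,\infty]$ is continuous, and $W(F)<\infty$ exactly when $\det F>0$.
* **(H2)** $|F|^p\le C(1+W(F))$.
* **(H3)** $W(AFB)\le C(1+W(F))$ for all $F$ and all $A,B$ in a neighbourhood of the identity.

By Gronwall's inequality, (H3) follows from Ball's stress conditions $|DW(F)F^T|+|F^TDW(F)|\le C(1+W(F))$ [B2]. It also holds whenever $1+W$ is comparable to $1+|F|^p+|\operatorname{cof}F|^q+\theta(\det F)$ with $\theta(t)=t^r+t^{-s}$ or $\theta(t)=|\log t|^s$.

Write $Q_r=(-r,r)^n$ and
$$W_p(F)=\inf\Big\{\frac1{|Q_1|}\int_{Q_1}W(F+\nabla\varphi)\,dx:\ \varphi\in W^{1,p}_0(Q_1;\mathbb R^n)\Big\}.$$
Following Ball and Murat [BM], $W$ is *$W^{1,p}$-quasiconvex* if $W=W_p$.

### Previous results

Ball and Murat showed that $W^{1,p}$-quasiconvexity is necessary for weak lower semicontinuity. It is sufficient when $0\le W\le C(1+|F|^p)$, by Morrey [Mo] and Acerbi–Fusco [AF], but this bound excludes (H1). Under (H1), existence theory has rested on polyconvexity [B1]. The quasiconvex case is Problem 1 of [B2]; see also [BK2, §7]. The strongest partial results known to me are these.

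* Benešová–Kružík [BK1] and Benešová–Kampschulte [BKa] treat planar sequences that are uniformly bi-Lipschitz or uniformly quasiconformal, respectively.
* Astala, Faraco, Guerra, Koski and Kristensen [AFGKK] treat planar homeomorphisms whose distortions $K$ are bounded in $L^q$. They assume *principal* quasiconvexity and the lower-order growth $|W|\le C(1+\max\{|F|^r,-\log\det F,K_F\})$, with $r<2$ and $q>r/(2-r)$.
* Conti–Dolzmann [CD] treat $W$ comparable to $|F|^p+\theta(\det F)$, with $\theta$ convex and $\theta(st)\le C(1+\theta(s))(1+\theta(t))$. Such $W$ satisfy (H3). They prove the upper bound for the relaxation. Their lower bound requires the quasiconvex envelope to be polyconvex.

The obstacle is that the usual cut-off $\eta u+(1-\eta)Fx$ destroys the sign of the Jacobian.

### New results

A *deformation* is a $W^{1,p}$ map with $\det\nabla u>0$ a.e. It is *non-interpenetrating* if it is a locally uniform limit of injective continuous maps. We call a deformation *regular* if at least one of the following holds:

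* $n=2$;
* it is non-interpenetrating;
* $|\operatorname{cof}\nabla u|^2/\det\nabla u\in L^1_{\rm loc}$.

Every map of finite energy is therefore regular under the optional hypothesis

* **(H4)** either $n=2$, or $|\operatorname{cof}F|^2/\det F\le C(1+W(F))$ whenever $\det F>0$.

For example, (H4) holds if $1+W\ge c(|\operatorname{cof}F|^q+(\det F)^{-s})$ with $2/q+1/s\le1$.

**Theorem 1.** Assume (H1)–(H3).

(a) If the $u_k$ are regular and $u_k\rightharpoonup u$ in $W^{1,p}$, then $\liminf\mathcal E(u_k)\ge\int_\Omega W_p(\nabla u)$.

(b) If $u$ is regular and $\mathcal E(u)<\infty$, there are $u_k\in u+W_0^{1,p}$ with $u_k\rightharpoonup u$ and $\limsup\mathcal E(u_k)\le\int_\Omega W_p(\nabla u)$.

**Corollary 2.** Assume (H1)–(H4).

(a) $\mathcal E$ is sequentially weakly lower semicontinuous on $W^{1,p}$ if and only if $W$ is $W^{1,p}$-quasiconvex.

(b) If $P\le W\le C(1+P)$ for some polyconvex $P$, then the relaxation of $\mathcal E$ is $\int_\Omega W_p(\nabla u)$.

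**Corollary 3.** Assume (H1)–(H3), and let $W$ be $W^{1,p}$-quasiconvex. Let $\Omega$ be a Lipschitz domain, let $\Gamma_D\subset\partial\Omega$ have positive surface measure, let $f\in(W^{1,p})^*$, and let $\mathcal E(u_0)<\infty$. Subject to $u=u_0$ on $\Gamma_D$, the functional $\mathcal E(u)-\langle f,u\rangle$ attains its minimum

(a) over $W^{1,p}$, if (H4) holds;

(b) over non-interpenetrating deformations, if $u_0$ is one.

The test maps in $W_p$ are Sobolev maps, which by Corollary 2(a) is the sharp condition for semicontinuity. Whether Lipschitz test maps give the same condition is a Lavrentiev-type question that is not addressed here. Incompressible materials and the case $p=n=3$ are not covered.

All these results follow from a cut-off theorem.

**Theorem 4.** There are $\delta>0$ and $R\in\mathbb N$, depending only on $n$, with the following property. Let $m\ge2$ be an integer. Let $u$ be a regular deformation of $Q_{m+R}$ with $|u-\mathrm{id}|\le\delta$ and with energy at most $E$ on each unit lattice cube. Put $U=Q_{m+1}\setminus\overline{Q_{m-1}}$. Then there is $v\in\mathrm{id}+W_0^{1,p}(U;\mathbb R^n)$ with $v=u$ near $\partial Q_m$ and
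$$\int_UW(\nabla v)\le C(W,p,E)\,m^{n-1}.$$

### Method

The starting point is an idea of Kružík, Melching and Stefanelli [KMS] in finite plasticity. They factor a deformation as $y_{\rm e}\circ y_{\rm p}$ and compute the elastic energy on the intermediate configuration, which they require to be a uniformly regular domain. We use such factorizations to build competitors, since composition preserves the sign of the Jacobian. Composition also underlies the upper bound in [CD].

Here the quantitative regularity of the intermediate configurations has to be proved (§§3–4). It allows us to fill a hole in a deformation with bounded energy (§5), by a quantitative form of Brown's shrinking argument [Br]. In §6 we reduce Theorem 4 to filling holes, by a variant of the immersion tricks of Kirby [Ki] and Sullivan [Su].

## 2. Tools

For $A\in GL^+(n)$ let $\kappa(A)=\max\{\|A\|,\|A^{-1}\|\}$. By polar decomposition, $A$ is a product of at most $C(1+\log\kappa(A))$ matrices from the neighbourhood in (H3). Hence, for some $K$,
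$$1+W(AFB)\le C\,\kappa(A)^K\kappa(B)^K\,(1+W(F)).\tag{1}$$

We use the following published results.

**(T1) Deformations** [Š, FG]. A deformation $w$ is continuous and satisfies the area formula, so preimages of null sets are null. For open $G$ compactly contained in its domain and $\zeta\in C_c(\mathbb R^n\setminus w(\partial G))$,
$$\int_G\zeta(w)\det\nabla w=\int\zeta(y)\deg(w,G,y)\,dy.$$
On compact subsets, and for $0<\Delta\le1$, the inequality $|x-x'|\le\epsilon(\Delta)$ implies $|w(x)-w(x')|<\Delta$, where
$$\epsilon(\Delta)=\exp(-C\Delta^{-2})\quad(n=2),\qquad\epsilon(\Delta)=c\,\Delta^{p/(p-3)}\quad(n=3).\tag{2}$$
The constants depend on $w$ only through a bound for $\|\nabla w\|_p$. For $n=3$, $w$ is differentiable a.e.

**(T2) Planar extension** [DP, Ko]. An $L$-bi-Lipschitz embedding of the unit circle in $\mathbb R^2$ extends to a $CL^4$-bi-Lipschitz homeomorphism of $\mathbb R^2$.

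**(T3) Least-area spheres** [MY]. Let $X$ be a compact Riemannian 3-manifold with strictly convex boundary and $\pi_2(X)\ne0$. Among homotopically nontrivial smooth maps $\mathbb S^2\to X$ there is one of least area that is an embedding or double covers an embedded projective plane.

**(T4) Immersions** ([H]; [EM, Theorem 7.2.1], relative form). Let $e\subset\mathbb R^n$ be a closed cube of dimension less than $n$. Let $\alpha$ be a local diffeomorphism into $\mathbb R^n$ defined near the relative boundary $\partial e$. Let $A:e\to GL^+(n)$ be a continuous extension of $\nabla\alpha|_{\partial e}$. Then there is a local diffeomorphism defined near $e$ and equal to $\alpha$ near $\partial e$, whose gradient along $e$ is homotopic to $A$ relative to $\partial e$.

## 3. A quantitative Schoenflies theorem

A *grid of mesh $\epsilon$* is a translate of the cubical complex with vertices $\epsilon\mathbb Z^n$. A *lattice* curve, disc or sphere is a subcomplex of that topological type. In this section constants are absolute.

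**Proposition 5.** Let $S\subset[0,M]^n$, $M\ge2$, be a lattice $(n-1)$-sphere in the unit grid. The compact region bounded by $S$ is an $L$-bi-Lipschitz image of $\overline{B_1}$, where $L\le M^C$ if $n=2$ and $\log L\le M^C$ if $n=3$.

A simple closed lattice curve in $[0,M]^n$ has an $M^C$-bi-Lipschitz parametrization by the circle. So (T2) settles the case $n=2$. For $n=3$ we make Alexander's plane-sweep argument [A] quantitative.

Identify $\mathbb R^k\cup\{\infty\}$ with $\mathbb S^k$, carrying the chordal metric. Two elementary facts will be used.

* On $[0,M]^k$ the chordal and Euclidean metrics differ by a factor of at most $CM^2$.
* An $L$-bi-Lipschitz homeomorphism $f$ of $\mathbb R^k$ with $|f(0)|\le L$ is chordally $(2L)^C$-bi-Lipschitz.

It follows that (T2) also holds in $\mathbb S^2$, with constant $(2L)^C$. Indeed, the curve has length at most $2\pi L$, so it misses a disc of radius $c/L$, and we project stereographically from the centre of that disc.

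Let $\ell(S)\in[0,\infty]$ be the infimum of $\log L$ over $L$-bi-Lipschitz homeomorphisms of $\mathbb S^3$ that take $S$ to an equatorial sphere. It suffices to prove $\ell(S)\le M^C$.

A *prism* is the boundary of the product of a planar lattice disc and a lattice interval. By (T2), a prism in $[0,M]^3$ has $\ell\le C\log M$.

Suppose $P_0,P_1,P_2$ are lattice discs, any two of which meet exactly in their common boundary $\gamma$. We then say that $S=P_1\cup P_2$ *splits* into $S_1=P_0\cup P_1$ and $S_2=P_0\cup P_2$.

**Lemma 6.** For a splitting inside $[0,M]^3$,
$$\ell(S)\le\ell(S_2)+C\big(\ell(S_1)+\log M\big).$$

*Proof.* View $\mathbb S^3\subset\mathbb C^2$. Let $H$ be $L$-bi-Lipschitz with $H(S_1)=\{\operatorname{Im}z_2=0\}$. Straighten $H(\gamma)$ inside this 2-sphere by a map $f$ from (T2), and extend $f$ to $\mathbb S^3$ by $(r\xi,x_4)\mapsto(rf(\xi),x_4)$. After composing, $H$ is $(LM)^C$-bi-Lipschitz and
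$$H(\gamma)=\{z_2=0\},\quad H(P_0\setminus\gamma)=\{\arg z_2=0\},\quad H(P_1\setminus\gamma)=\{\arg z_2=\pi\}.$$
Since $P_2\setminus\gamma$ is connected, we may assume that its image lies in $\{\operatorname{Im}z_2>0\}$.

Two lattice squares $\sigma,\sigma'$ at distance less than 1 intersect, and then $\operatorname{dist}(x,\sigma')=\operatorname{dist}(x,\sigma\cap\sigma')$ for $x\in\sigma$. Therefore $\operatorname{dist}(x,\gamma)\le CM\operatorname{dist}(x,S_1)$ for $x\in P_2$. It follows that
$$H(P_2\setminus\gamma)\subset\{\beta\le\arg z_2\le\pi-\beta\},\qquad\beta=(LM)^{-C}.$$

Choose a $C/\beta$-bi-Lipschitz homeomorphism $\omega$ of $\mathbb R/2\pi\mathbb Z$ that fixes $[\beta,\pi-\beta]$ pointwise and sends $\pi$ to $2\pi$. Put $J(z_1,z_2)=(z_1,|z_2|e^{i\omega(\arg z_2)})$. Then $H^{-1}JH$ is $(LM)^C$-bi-Lipschitz, fixes $P_2$, and maps $P_1$ onto $P_0$. So it maps $S$ onto $S_2$. ∎

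The roles of $S_1$ and $S_2$ are interchangeable. Consequently, if repeated splitting inside $[0,M]^3$ turns $S$ into $k$ prisms, then
$$\ell(S)+\log M\le C_0k^b\log M\tag{3}$$
for an absolute integer $b$. To see this, argue by induction, and label the first splitting so that $S_1$ and $S_2$ yield $k_1\le k_2$ prisms. Then apply Lemma 6 and the inequality $k_2^b+Ck_1^b\le(k_1+k_2)^b$, which holds for $b\ge C$.

*Proof of Proposition 5 for $n=3$.*

*Step 1: cutting between the levels.* The planes $x_3\in\mathbb Z+\frac12$ meet $S$ in $N\le CM^3$ disjoint simple closed curves $c_1,\dots,c_N$. Order them by increasing enclosed area. Between consecutive integer heights, $S$ consists of vertical cylinders over these curves. Refine the grid to mesh $1/(2N+2)$, and put $d_i=(N+1-i)/(2N+2)$.

For $i=1,\dots,N$ in turn, replace the vertical band of half-height $d_i$ about $c_i$ by the two horizontal discs that close its ends. Curves inside $c_i$ have already been treated, with taller bands, and curves surrounding $c_i$ have not. So the discs meet the current surface only in their boundaries. Each replacement consists of two splittings and produces one prism, which we set aside.

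Each remaining sphere $S'$ meets just one plane $\Pi=\{x_3=k\}$ with $k\in\mathbb Z$. The components of $S'\setminus\Pi$ are *cups*: vertical cylinders over simple closed lattice curves in $\Pi$, closed at the far end by a horizontal disc. There are $2N$ cups altogether.

*Step 2: a sphere $S'$ of this form with $r$ cups splits into $r$ prisms.* Let $G$ be the 1-skeleton of $S'\cap\Pi$. Every component of $S'\setminus G$ is an open disc bounded by a cycle of $G$. If $G$ were disconnected or had a cut vertex, then $S'$ would be disconnected or have a cut point. So $G$ is a 2-connected plane graph, and each of its faces in $\Pi$ is bounded by a cycle.

Suppose $\Pi\setminus S'$ has a bounded component. Its closure is then a lattice disc that meets $S'$ exactly in its boundary, and we split along it. The two new spheres have the same form and share out the cups. Each receives at least one cup, because no sphere lies in a plane. So we can use induction on $r$.

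If there is no bounded component, then $S'\cap\Pi$ is a disc. Its complement in $S'$ is a single cup, and $S'$ is a prism.

Thus $S$ splits into $3N$ prisms. Apply (3) in the refined grid, which after rescaling has size $(2N+2)M$. This gives $\ell(S)\le M^C$. ∎

## 4. The intermediate configurations

In this section and the next, $w$ is a regular deformation of $\mathbb A=\{1<|x|<5\}$ with
$$|w-\mathrm{id}|\le\tfrac1{10},\qquad\int_{\mathbb A}W(\nabla w)\le E.\tag{4}$$
Constants depend only on $W$, $p$ and $E$. We use (2) on $\{5/4\le|x|\le4\}$. For $t\in[2,3]$ define the open sets
$$I_t=\overline{B_1}\cup\{|w|<t\},\qquad O_t=(\mathbb R^n\setminus B_5)\cup\{|w|>t\}.$$

**Proposition 7.** Let $2\le s<t\le3$ and $\Delta=t-s$. There is an $L$-bi-Lipschitz image $D\subset\mathbb R^n$ of $\overline{B_1}$ with
$$I_s\subset D\subset\mathbb R^n\setminus O_t,\qquad\log L\le C\Delta^{-C}.$$

The proof needs four lemmas.

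**Lemma 8.** The sets $I_t$ and $O_t$ are connected.

*Proof.* The first contains $\{|x|<t-\frac1{10}\}$ and the second contains $\{|x|>t+\frac1{10}\}$. Any further component $G$ lies in the shell between these sets, and $w(\partial G)\subset\partial B_t$. The degree $\deg(w,G,\cdot)$ vanishes at $0$ and near infinity, hence everywhere off $\partial B_t$. But $w(G)$ misses $\partial B_t$ and $\det\nabla w>0$ a.e. This contradicts (T1). ∎

In the next three lemmas $n=3$. Put $Y=\{2<|y|<3\}$ and $G=\{3/2<|x|<7/2\}$. By (4), $\deg(w,G,\cdot)=1$ on $Y$. By (T1), almost every $y\in Y$ has exactly one preimage under $w$, which we denote by $h(y)$.

**Lemma 9.** For a.e. $\tau\in(2,3)$ there are continuous maps $h_i:\partial B_\tau\to\overline G$ with $w\circ h_i\to\mathrm{id}$ uniformly.

*Proof.* Suppose first that injective continuous maps $w_i$ converge locally uniformly to $w$. By degree, $w_i(G)\supset\partial B_\tau$ for large $i$. Take $h_i=w_i^{-1}$.

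Suppose instead that $|\operatorname{cof}\nabla w|^2/\det\nabla w\in L^1_{\rm loc}$. As in [Š], the area formula and Piola's identity give, for $\zeta\in C_c^\infty(Y;\mathbb R^3)$,
$$\int_Yh\operatorname{div}\zeta=\int_Gx\,(\operatorname{div}\zeta)(w)\det\nabla w=-\int_G(\operatorname{cof}\nabla w)^T\zeta(w)=-\int_Y\big((\nabla w)^{-1}\circ h\big)\zeta.$$
Hence
$$\int_Y|\nabla h|^2=\int_{w^{-1}(Y)}\frac{|\operatorname{cof}\nabla w|^2}{\det\nabla w}<\infty.$$
For a.e. $\tau$ we have $h\in W^{1,2}(\partial B_\tau)$ and $w\circ h=\mathrm{id}$ a.e. on $\partial B_\tau$.

Following [SU], let $h_r(y)$ be the mean of $h$ over $\partial B_\tau\cap B_r(y)$. By the two-dimensional Poincaré inequality, this cap contains a point $y'$ with $w(h(y'))=y'$ and
$$|h_r(y)-h(y')|^2\le C\int_{\partial B_\tau\cap B_r(y)}|\nabla h|^2.$$
The right side tends to $0$ as $r\to0$, uniformly in $y$. Since $w$ is uniformly continuous on $\overline G$, we get $w\circ h_r\to\mathrm{id}$ uniformly. ∎

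Lemma 9 is the only place where regularity of $w$ is needed.

**Lemma 10.** Let $2\le s<t\le3$ and $\Delta=t-s$. There are $\tau\in(s,t)$ and a smooth map $g:\partial B_\tau\to\{s<|w|<t\}$ with $|g-\mathrm{id}|<1$ and area at most $C/\Delta$.

*Proof.* Call $x\in w^{-1}(Y)$ *good* if $w$ is differentiable at $x$, $\det\nabla w(x)>0$, and $w^{-1}(w(x))=\{x\}$. Almost every point of $w^{-1}(Y)$ is good.

Fix $\epsilon<1/10$ with $2\epsilon\le\epsilon(\Delta/4)$. By Fubini's theorem there is a grid of mesh $\epsilon$ whose union of lines $\mathcal L$ has three properties:

* $w$ is locally absolutely continuous along each line;
* $\mathcal H^1$-a.e. point of $\mathcal L\cap w^{-1}(Y)$ is good;
* $\int_{\mathcal L\cap\mathbb A}|\nabla w|\,d\mathcal H^1\le C\epsilon^{-2}$.

Apply the one-dimensional area formula to $|w|$ on $\mathcal L$. It yields a $\tau$ in the middle third of $(s,t)$, admissible in Lemma 9, such that $\mathcal L\cap\{|w|=\tau\}$ consists of $N\le C\epsilon^{-2}/\Delta$ good points $x_a$. We may also require that no $x_a$ is a vertex, and that $|w|$ has nonzero derivative along $\mathcal L$ at each $x_a$.

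Put $y_a=w(x_a)$ and $l_a(y)=x_a+\nabla w(x_a)^{-1}(y-y_a)$. As $y\to y_a$, all preimages of $y$ tend to $x_a$. By differentiability they lie within $o(|y-y_a|)$ of $l_a(y)$. Moreover, $l_a(\partial B_\tau)$ is transverse to $\mathcal L$ at $x_a$. So for small $r$, and for $y\in\partial B_\tau$ with $0<|y-y_a|\le2r$, all preimages of $y$ lie in the open ball about $l_a(y)$ of radius $\operatorname{dist}(l_a(y),\mathcal L)$.

By compactness, for large $i$:

* $h_i(y)$ lies in that ball when $r\le|y-y_a|\le2r$;
* $h_i(y)\notin\mathcal L$ when $|y-y_a|\ge r$ for all $a$.

Interpolate linearly between $l_a$ and $h_i$ on these annuli, and then smooth. For small $r$ and large $i$ we obtain a smooth map $g_0$ with $|w\circ g_0-\mathrm{id}|<\Delta/12$. It equals $l_a$ near $y_a$, and $g_0^{-1}(\mathcal L)=\{y_1,\dots,y_N\}$.

It remains to control the area, which we do by a projection of Federer–Fleming type. Let $\Theta$ act on each coordinate by a smooth nondecreasing function that sends every number at distance at least $\nu$ from the grid values to the midpoint of its grid interval. Then $|\Theta-\mathrm{id}|<2\epsilon$. The rank of $\nabla\Theta$ is at most one unless two coordinates are within $\nu$ of grid values.

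For small $\nu$, this exception occurs along $g_0$ only near the points $y_a$. There $g_0$ parametrizes a graph over those two coordinates, and $\Theta\circ g_0$ covers a square of side $\epsilon$ once. So $g=\Theta\circ g_0$ has area $N\epsilon^2\le C/\Delta$. Finally, $|w\circ g-\mathrm{id}|<\Delta/3$, which gives the other two assertions. ∎

**Lemma 11.** Let $\Sigma\subset\mathbb A$ be a smooth embedded sphere enclosing $B_{3/2}$, and let $\epsilon<1/10$. Within distance $2\epsilon$ of $\Sigma$ there is a lattice sphere enclosing $B_1$, with mesh at least $c\epsilon/(1+\epsilon^{-2}\operatorname{area}\Sigma)$.

*Proof.* By Sard's theorem and averaging, some grid of mesh $\epsilon$ is transverse to $\Sigma$ and has lines meeting $\Sigma$ in $N\le3\epsilon^{-2}\operatorname{area}\Sigma$ points. The grid squares meet $\Sigma$ in arcs and circles. Discard the circles. The arcs form a graph $\Gamma\subset\Sigma$, which meets the boundary of each grid cube in disjoint cycles.

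We redraw $\Gamma$ and cap these cycles in the grid of mesh $\epsilon/(30(N+1))$, using the following *nesting construction*. Let $Z$ be a square or a cube. Let $\pi_d$ be the nearest-point projection onto the concentric square or cube at depth $d$. Let $c_i\subset\partial Z$ be disjoint noncrossing pairs of points, or disjoint cycles, respectively, avoiding the corners. Let $P_i\subset\partial Z$ be the closed side of $c_i$ that misses a fixed corner. The sets $P_i$ are nested or disjoint. Choose distinct lattice depths $d_i$, with $d_i<d_k$ whenever $P_i\subsetneq P_k$, and cap $c_i$ by
$$\pi_{d_i}(P_i)\ \cup\bigcup_{0\le d\le d_i}\pi_d(c_i).$$

Now proceed in three stages.

1. Move the vertices of $\Gamma$ to distinct fine lattice points in the middle thirds of their edges, keeping their order.
2. In each square, redraw the arcs by the nesting construction, with depths in $(\epsilon/10,\epsilon/5)$.
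3. In each cube, cap the redrawn cycles by the nesting construction, with depths in $(0,\epsilon/10)$.

After stage 2 the arcs are disjoint, and within distance $\epsilon/10$ of the edges they run perpendicular to the edges. So in stage 3 each fibre of $\pi_d|_{\partial Z}$ is contained in one cycle or misses them all. The caps are therefore lattice discs. They are disjoint, because $d_k>d_i$ implies $c_k\cap P_i=\emptyset$.

Let $S'$ be the union of the caps. It is homeomorphic to a thin neighbourhood of $\Gamma$ in $\Sigma$ with its boundary circles capped off. That neighbourhood is planar, so every component of $S'$ is a sphere. A ray of the coarse grid starting in $B_1$ crosses $S'$ as often as it crosses $\Sigma$, which is an odd number of times. Hence some component of $S'$ encloses $B_1$. It lies in cubes that meet $\Sigma$. ∎

*Proof of Proposition 7.* By Lemma 8 and Proposition 5, it suffices to find a lattice sphere in $\{s<|w|<t\}$ that encloses $0$. Its mesh must be at least $\exp(-C\Delta^{-2})$ if $n=2$, and at least $c\Delta^C$ if $n=3$. Put $\epsilon=\frac1{20}\min\{1,\epsilon(\Delta/4)\}$.

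Let $n=2$ and $\tau=(s+t)/2$. Take the union of the squares of mesh $\epsilon$ that meet $I_\tau$. Its boundary mod 2 is an edge-disjoint union of simple closed lattice curves, and by parity one of them encloses $0$. Each boundary edge separates a square that meets $I_\tau$ from one that does not. So $\big||w|-\tau\big|<\Delta/4$ on this curve.

Let $n=3$, and let $(s',t')$ be the middle third of $(s,t)$. Take $g$ from Lemma 10 for $(s',t')$. It has winding number 1 about $0$. Choose a compact connected smooth 3-manifold $X_0\subset\{s'<|w|<t'\}$ that contains the image of $g$ in its interior. The connected sets $I_{s'}$ and $O_{t'}$ lie in two different components of $\mathbb R^3\setminus X_0$. Let $X$ be the complement of these two components. Then $X\subset\{s'\le|w|\le t'\}$, and $g$ is homotopically nontrivial in $X$.

Give $X$ a metric that dominates the Euclidean one, equals it near the image of $g$, and makes $\partial X$ strictly convex. For the last property, use a large multiple of a warped product metric in a thin collar. No projective plane embeds in $\mathbb R^3$. So (T3) gives an embedded, homotopically nontrivial sphere $\Sigma\subset X$ of Euclidean area at most $C/\Delta$.

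The sphere $\Sigma$ encloses $I_{s'}$. Otherwise the ball it bounds [A] would miss both components of $\mathbb R^3\setminus X$, and $\Sigma$ would be null-homotopic in $X$. Lemma 11 and (2) finish the proof. ∎

## 5. Filling a hole

**Proposition 12.** Under (4), there is a continuous $v\in W^{1,p}(B_5;\mathbb R^n)$ with
$$v=w\ \text{ on }\{4<|x|<5\},\qquad|v|\le6,\qquad\int_{B_5}W(\nabla v)\le C(W,p,E).$$

We shrink $\overline{B_1}\cup\{|w|\le2\}$ to a point in the domain and $\overline{B_2}$ to a point in the target, at the same rate. The two scale factors cancel in the gradient, and volumes decay faster than the remaining distortion grows.

*Proof.* *Step 1: nested balls.* Put $t_j=2+1/j$. Apply Proposition 7 to the interval $((t_j+t_{j+1})/2,\,t_j)$, obtaining bi-Lipschitz homeomorphisms $H_j:\overline{B_1}\to D_j$. Then $D_{j+1}\subset D_j$, and
$$t_{j+2}\le|w|\le t_j\quad\text{on }D_j\setminus D_{j+1}.\tag{5}$$
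The values of $|w|$ on $\partial D_j$ and on $\partial D_{j+1}$ differ by at least $1/(2j(j+1))$. So (2) bounds $\operatorname{dist}(\partial D_j,D_{j+1})$ from below. Hence there are $b,C\ge1$ such that, with $L_j=\exp(Cj^b)$,
$$H_j\text{ is }L_j\text{-bi-Lipschitz},\qquad H_j^{-1}(D_{j+1})\subset B_{1-1/L_j}.$$
Set
$$\lambda_j=\exp(-j^{b+1}),\qquad R_j=\lambda_1\cdots\lambda_j\le\exp\Big(-\frac{j^{b+2}}{b+2}\Big),\qquad\Lambda_j=\exp(C'j^{b+1}),$$
where $C'$ is a sufficiently large constant.

*Step 2: shrinking the domain.* Let $\rho_j$ be the radial homeomorphism of $\overline{B_1}$ that equals $\lambda_jx$ for $|x|\le1-1/L_j$, fixes $\partial B_1$, and is affine in the radius in between. Define $k_j=H_j\rho_jH_j^{-1}$ on $D_j$, and $k_j=\mathrm{id}$ elsewhere.

Then $k_j$ is an orientation-preserving, $CL_j^3/\lambda_j$-bi-Lipschitz homeomorphism of $\mathbb R^n$ that preserves $D_j$. On $D_{j+1}$, the map $\lambda_j^{-1}k_j$ is $L_j^2$-bi-Lipschitz.

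Let $\Psi_j=k_1\circ\dots\circ k_j$. When $\Psi_j$ is evaluated on $D_j$, each $k_i$ with $i<j$ is applied to points of $D_{i+1}$. Therefore
$$R_j^{-1}\Psi_j\text{ is bi-Lipschitz on }D_j\text{ with constant }CL_j^3\lambda_j^{-2}\prod_{i<j}L_i^2\le\Lambda_j.\tag{6}$$

Put $V_j=\Psi_j(D_j)$. Since $V_{j+1}=\Psi_j(D_{j+1})$, these compact sets decrease. By (6) they shrink to a single point $x_*$.

We have $\Psi_{j+1}=\Psi_j$ outside $D_{j+1}$. So the formulas $\phi=\Psi_j^{-1}$ on $\mathbb R^n\setminus V_{j+1}$ are consistent. They define a locally bi-Lipschitz, orientation-preserving homeomorphism
$$\phi:\mathbb R^n\setminus\{x_*\}\to\mathbb R^n\setminus\textstyle\bigcap_jD_j.$$
It is the identity outside $D_1$, and it maps $V_j\setminus V_{j+1}$ onto $D_j\setminus D_{j+1}$.

*Step 3: shrinking the target.* For $|y|>2$ put $\psi(y)=\sigma(|y|)\,y/|y|$. Here $\sigma(t)=t$ for $t\ge3$, $\sigma(t_j)=R_j$ for $j\ge2$, and $\sigma$ is affine on each $[t_{j+1},t_j]$. The singular values of $\nabla\psi$ are $\sigma'$ and $\sigma/|y|$. Thus $\det\nabla\psi>0$ and
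$$\kappa(R_j^{-1}\nabla\psi)\le\Lambda_j\quad\text{a.e. on }\{t_{j+2}\le|y|\le t_j\}.\tag{7}$$

*Step 4: the energy.* Define $v=\psi\circ w\circ\phi$ on $B_5\setminus\{x_*\}$, and $v(x_*)=0$. This map is continuous, is bounded by 6, and equals $w$ for $|x|>4$. It is locally of class $W^{1,p}$ away from $x_*$.

The chain rule applies, because $\psi$ is smooth off a null set of spheres whose preimage is null. On $V_j\setminus V_{j+1}$ it gives
$$\nabla v=\big(R_j^{-1}\nabla\psi(w\circ\phi)\big)\,\big(\nabla w\circ\phi\big)\,\big(R_j\nabla\phi\big).$$
Use (1) and (5)–(7), and change variables to the intermediate configuration:
$$\int_{V_j\setminus V_{j+1}}W(\nabla v)\le C\Lambda_j^{2K+n}R_j^n\int_{D_j\setminus D_{j+1}}\big(1+W(\nabla w)\big).$$
The factor $\Lambda_j^{2K+n}R_j^n\le\exp(Cj^{b+1}-cj^{b+2})$ is bounded in $j$. On $B_5\setminus D_1$ we have $\phi=\mathrm{id}$ and $\kappa(\nabla\psi(w))\le C$. Summing over $j$ gives the energy bound.

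By (H2), $\nabla v\in L^p$. A point is removable for Sobolev functions, so $v\in W^{1,p}(B_5)$. ∎

## 6. Proof of Theorem 4

The hypersurfaces $\partial Q_{m\pm(1-2^{-j})}$, $j\ge0$, divide $U$ into layers of thickness $2^{-j}$, $j\ge1$. Tile each layer by closed dyadic cubes $T$ of side $r_T=2^{-j}$, and call $j$ their *level*. Put
$$N_T(a)=\{x:\operatorname{dist}(x,\partial T)<ar_T\}.$$

**Lemma 13.** There are $a\in(0,1/4)$ and $C$, depending only on $n$, and a smooth map $\alpha:\bigcup_TN_T(a)\to\mathbb R^n$ with the following properties. It is the identity within distance $a/4$ of $\partial Q_m$. On each $N_T(a)$,
$$\det\nabla\alpha>0,\qquad|\alpha-\mathrm{id}|+\kappa(r_T\nabla\alpha)+r_T^2|\nabla^2\alpha|\le C.\tag{8}$$

*Proof.* A *cell of level $j$* is a proper face of a level-$j$ tile that is not contained in a layer of level $j+1$. The cells form a cell complex on $\bigcup_T\partial T$. The boundary of a level-$j$ cell consists of boundedly many cells of levels $j$ and $j+1$.

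We define germs of $\alpha$ along the cells, by induction on dimension. At a vertex $q$ of level $j$ put
$$\alpha(x)=z(q)+2^{j-1}(x-q),\qquad z(q)=\tfrac12\lfloor2q\rfloor,$$
with the integer part taken coordinatewise. Along cells contained in $\partial Q_m$ put $\alpha=\mathrm{id}$. This agrees with the definition at their vertices.

For a level-$j$ cell $e$ with lexicographically first corner $q_e$, the *normalized germ* is
$$\xi\mapsto\alpha(q_e+2^{-j}\xi)-z(q_e).$$
We arrange that all normalized germs belong to a finite list that does not depend on $m$.

For vertices $q,q'$ lying in one cell, $z(q)-z(q')$ belongs to a fixed finite set. So the edges present only finitely many normalized boundary data. For each datum, use (T4) to choose one extension whose gradient is homotopic, relative to the endpoints, to a path of positive multiples of the identity matrix. Use this extension for every edge with that datum that is not contained in $\partial Q_m$.

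If $n=3$, the 2-cells now also present finitely many normalized boundary data. By the choice on the edges, the loop $\nabla\alpha|_{\partial e}$ is null-homotopic in $GL^+(3)$. So (T4) applies again, and we choose one extension for each datum.

Fix representatives of the finitely many normalized germs. Only finitely many normalized pairs of intersecting cells and their germs occur. Hence the representatives agree on neighbourhoods of the intersections of uniform relative size. For small $a$, a point within relative distance $a$ of two cells is within relative distance $Ca$ of their intersection, which is nonempty. So the representatives glue on $\bigcup_TN_T(a)$. The bounds (8) follow from finiteness of the list. ∎

*Lifting $u$.* Choose $R$ so that the image of $\alpha$ lies in $Q_{m+R-1}$. By (8) and the inverse function theorem, there are $a'\in(0,a/2)$ and $c>0$, depending only on $n$, with the following property. For $x\in N_T(a')$, the map $\alpha$ is injective on $B(x,a'r_T)$, the image of this ball contains $B(\alpha(x),c)$, and the inverse is $Cr_T$-Lipschitz on the latter ball.

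Let $2\delta<c$. For $x\in N_T(a')$ define $\tilde u(x)\in B(x,a'r_T)$ by
$$\alpha(\tilde u(x))=u(\alpha(x)).$$
Then
$$|\tilde u-\mathrm{id}|\le C\delta r_T\quad\text{on }N_T(a').\tag{9}$$
Tiles with overlapping neighbourhoods have side ratio at most 2. So for small $\delta$ the definition does not depend on $T$. Also $\tilde u=u$ near $\partial Q_m$.

Locally $\tilde u=\alpha^{-1}\circ u\circ\alpha$, and hence
$$\nabla\tilde u=\big(r_T\nabla\alpha(\tilde u)\big)^{-1}\,(\nabla u\circ\alpha)\,\big(r_T\nabla\alpha\big).$$
Cover $N_T(a')$ by boundedly many balls on which $\alpha$ is injective. The image of each ball meets boundedly many unit cubes. By (1) and a change of variables,
$$\int_{N_T(a')}\big(1+W(\nabla\tilde u)\big)\le C(1+E)\,r_T^n.\tag{10}$$

The deformation $\tilde u$ is regular on $N_T(a')$. Integrability of $|\operatorname{cof}|^2/\det$ transfers by the same change of variables. If instead injective continuous maps $u_i$ converge locally uniformly to $u$, their lifts $\tilde u_i$ converge uniformly to $\tilde u$. These lifts are injective. Indeed, $\tilde u_i(x)=\tilde u_i(x')$ forces $\alpha(x)=\alpha(x')$ and $|x-x'|\le C\delta r_T$, so $x=x'$.

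*Filling the tiles.* Fix an orientation-preserving bi-Lipschitz homeomorphism of $\mathbb R^n$ that takes the open unit cube to $B_5$ and its inner collar of width $a'$ to $\mathbb A$. Rescale $T$ to the unit cube and conjugate $\tilde u$ by this map. By (1), (9) and (10), the result satisfies (4) with energy bound $C(1+E)$, provided $\delta$ is small in terms of $n$.

Proposition 12, transported back to $T$, gives a map $v$ on $T$ with
$$v=\tilde u\text{ near }\partial T,\qquad|v-\mathrm{id}|\le Cr_T,\qquad\int_TW(\nabla v)\le C(W,p,E)\,|T|.$$
These maps glue to a continuous $v\in W^{1,p}_{\rm loc}(U)$ that equals $u$ near $\partial Q_m$. Its energy is at most $C|U|\le Cm^{n-1}$, so $v\in W^{1,p}(U)$ by (H2). Finally, $|v-\mathrm{id}|\le C\operatorname{dist}(\cdot,\partial U)$, so $v-\mathrm{id}\in W_0^{1,p}(U)$. ∎

## 7. Proofs of Theorem 1 and the corollaries

If $\det F\le0$, then $W_p(F)=\infty$, because the determinant is a null Lagrangian on $W^{1,p}$. On $GL^+(n)$ the function $W_p$ is upper semicontinuous. To see this, multiply a competitor on the left by a matrix near the identity, and use (H3) and dominated convergence. In particular, $W_p$ is Borel.

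**Proof of Theorem 1(a).** We use the blow-up method of Fonseca and Müller [FM]. We may assume that $\mathcal E(u_k)$ has a finite limit and that $W(\nabla u_k)\,dx\overset*\rightharpoonup\mu$.

First we show that $\det\nabla u>0$ a.e. By [Mü], the nonnegative Jacobians $\det\nabla u_k$ converge weakly in $L^1_{\rm loc}$ to $\det\nabla u$. So they tend to $0$ in $L^1(Z)$ for every compact $Z\subset\{\det\nabla u\le0\}$. By (H1) and (H2), $W(F)\to\infty$ uniformly as $\det F\to0$. Hence $|Z|=0$.

Let $\vartheta$ be the density of the absolutely continuous part of $\mu$. At almost every $x_0$, with $F=\nabla u(x_0)$, the following hold as $r\to0$:

* $r^{-n}\mu(x_0+rZ)\to\vartheta(x_0)|Z|$ for every compact cube $Z$;
* the maps $F^{-1}(u(x_0+r\,\cdot)-u(x_0))/r$ tend to $\mathrm{id}$ in $L^1_{\rm loc}$.

It suffices to prove $\vartheta(x_0)\ge W_p(F)$ at such points. The integrand $W^F(G)=W(FG)$ satisfies (H1)–(H3).

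Fix $m$. Choose $r_i\to0$, and then $k_i\to\infty$ fast enough, and put
$$\hat u_i(x)=F^{-1}\big(u_{k_i}(x_0+r_ix)-u(x_0)\big)/r_i.$$
These regular deformations tend to $\mathrm{id}$ in $L^1(Q_{m+R+1})$. On every unit lattice cube $Z$ there, $\limsup_i\int_ZW^F(\nabla\hat u_i)\le\vartheta(x_0)$. By (H2) and (2), the convergence is uniform on $Q_{m+R}$.

For large $i$, apply Theorem 4 to $\hat u_i$ and $W^F$ with $E=\vartheta(x_0)+1$. Use $\hat u_i$ on $Q_m$ and $v$ on $Q_{m+1}\setminus Q_m$. After multiplication by $F$ and rescaling, this is a competitor for $W_p(F)$. Letting $i\to\infty$ gives
$$(2m+2)^n\,W_p(F)\le(2m)^n\,\vartheta(x_0)+Cm^{n-1},$$
with $C$ independent of $m$. Now let $m\to\infty$. ∎

**Proof of Theorem 1(b).** Fix $\eta\in(0,1)$. Let $x_0$ be a point as above for $\mu=W(\nabla u)\,dx$ that is also a Lebesgue point of $W(\nabla u)$ and of $W_p(\nabla u)$. For each $m$ and all sufficiently small $r$, the rescaling of $u$ satisfies the hypotheses of Theorem 4 for $W^F$, with $E=W(F)+1$.

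Choose $m$ so large that the bound in Theorem 4 is at most $\eta|Q_m|$. Use $v$ on $Q_m\setminus Q_{m-1}$. On $Q_{m-1}$ use a map with identity boundary values and mean $W^F$-energy at most $W_p(F)+\eta$. Scaling back, we obtain a modification of $u$ on $Q'=x_0+rQ_m$ with unchanged boundary values. For small $r$ its energy is at most
$$(W_p(F)+2\eta)|Q'|\le\int_{Q'}\big(W_p(\nabla u)+3\eta\big).$$

By Vitali's theorem there are finitely many disjoint such cubes, of diameter less than $\eta$, outside which $u$ has energy less than $\eta$. Modify $u$ on all of them. The resulting map $u_\eta\in u+W^{1,p}_0$ satisfies
$$\mathcal E(u_\eta)\le\int_\Omega W_p(\nabla u)+(3|\Omega|+1)\eta.$$
By (H2) and Poincaré's inequality on each cube, $\|u_\eta-u\|_p\le C\eta$. So $u_\eta\rightharpoonup u$ as $\eta\to0$. ∎

**Proof of Corollary 2.** Under (H4) every map of finite energy is regular. In (a), sufficiency is Theorem 1(a), and necessity is due to Ball and Murat [BM].

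For (b), Jensen's inequality gives $P\le W_p$, so $W\le C(1+W_p)$. Thus Theorem 1(b) applies whenever $\int_\Omega W_p(\nabla u)<\infty$. Theorem 1(a) gives the matching lower bound. ∎

**Proof of Corollary 3.** By (H2) and Poincaré's inequality, a minimizing sequence is bounded in $W^{1,p}$. A subsequence converges weakly and, by (2), locally uniformly. The boundary condition passes to the limit, and in case (b) so does non-interpenetration. In both cases the sequence consists of regular deformations. By Theorem 1(a) and $W=W_p$, the limit has finite energy and is a minimizer. ∎
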